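\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remn}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\TT}{\overline{\mathcal{T}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Intersection invariants of all orders\\ for 2-spheres in 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the secondary intersection invariant $\tau$ of Schneiderman and Teichner to all orders. Suppose that $\pi_1X$ is torsion-free and that the lower order invariants vanish on $\pi_2X$. Then the order $n$ intersections in a Whitney tower on 2-spheres $f$ in $X^4$ define a homotopy invariant $\tau_n(f)$, which vanishes exactly when $f$ admits a tower of order $n+1$.

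The target of $\tau_n$ is smaller than had been conjectured. We prove that every boundary link whose components have trivial Arf invariant bounds Whitney towers of all orders. Hence the higher-order Arf invariants of Conant, Schneiderman and Teichner are all zero. This disproves their conjecture and completes the computation of the Whitney tower filtration of classical links.

Without an assumption on $\pi_2X$, no quotient of the tree group carries a complete invariant in order 2, and the existence of a tower of order 7 is undecidable, even for simply connected $X$.
\end{abstract}

\section{Introduction}

Above dimension four, Wall's intersection numbers $\lambda$ and $\mu$ decide whether middle-dimensional spheres can be disjointly embedded \cite{W}. In a 4-manifold $X$ their vanishing only provides Whitney disks, and these may run through the spheres. Schneiderman and Teichner \cite{ST1} showed that a count of such intersections is a homotopy invariant $\tau(f)$. It vanishes precisely when, after a homotopy, the Whitney disks can be chosen with interiors missing the spheres. They predicted a sequence of further invariants, indexed by unitrivalent trees.

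The candidates were defined in \cite{ST2}. Pairing intersections by successive layers of Whitney disks gives a \emph{Whitney tower} $\W$ of some order $n$, and its unpaired intersections give a sum of trees $\tau_n(\W)$. The difficulty is to find relations which make this sum independent of $\W$ and still leave a complete obstruction to reaching order $n+1$. This has remained open even for $X=S^4$.

Let $X$ be a connected oriented 4-manifold and $\pi=\pi_1X$. We say that $X$ has property $(V_n)$ if every finite collection of 2-spheres in $X$ admits a Whitney tower of order $n$. Thus $(V_1)$ says that $\lambda$ and $\mu$ vanish on $\pi_2X$. For a leaf $v$ of a labelled tree $t$, write $\ell(v)$ for its label and $t_v$ for the rooted tree obtained by making $v$ the root. The bracket notation for trees is recalled in Section~\ref{sec:prelim}.

\begin{thm}\label{thm1}
Let $n\geq1$. Suppose that $X$ has property $(V_n)$ and that $\pi$ has no element of prime order dividing $2n+4$. Then for maps $f=(f_1,\dots,f_m)$ of 2-spheres into $X$, the element $\tau_n(f):=\tau_n(\W)$ is independent of the order $n$ tower $\W$ and depends only on the homotopy classes of the $f_i$. It lies in the abelian group $\TT_n(\pi,m)$ generated by order $n$ trees with leaves labelled by $\pi\times\{1,\dots,m\}$, modulo simultaneous translation of the labels by $\pi$ and the relations
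\[
\begin{array}{ll}
\mbox{\rm(AS)} & \la (I,J),K\ra+\la (J,I),K\ra=0,\\[3pt]
\mbox{\rm(IHX)} & \la (I,J),(K,L)\ra+\la (J,K),(I,L)\ra+\la (K,I),(J,L)\ra=0,\\[3pt]
\mbox{\rm(FR)} & \sum_{v\in t}\la \ell(v),(t_v,t_v)\ra=0,\\[3pt]
\mbox{\rm(HF)} & \sum_{v\in J}\la \ell(v),(t_v,t_v)\ra=0\quad\mbox{for } t=\la J,J\ra .
\end{array}
\]
In {\rm(FR)}, $t$ is any tree of order $(n-1)/2$. In {\rm(HF)}, $J$ is a rooted tree with $k\geq2$ leaves, $n=4k-3$, and $v$ runs over the leaves of one of the two copies of $J$. For arbitrary $\pi$ the conclusion holds after inverting $2n+4$.
\end{thm}

For $n=m=1$ the target is $\Z[\pi\times\pi]$ modulo the relations BC, SC and FR of \cite{ST1}, and $\tau_1=\tau$. The general framing relation FR is from \cite{CST1}. The \emph{half framing} relation HF is new. Every element of the target occurs when, for example, $\pi$ is free (Section~\ref{sec:examples}).

The next theorem says that the obstruction is complete. Its first assertion needs no hypothesis on $X$ or $\pi$.

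\begin{thm}\label{thm2}
If framed spheres or disks in $X$ support a tower $\W$ of order $n\geq0$ with $\tau_n(\W)=0$ in $\TT_n(\pi,m)$, then they admit a tower of order $n+1$. In the setting of Theorem~\ref{thm1}, therefore, $\tau_n(f)=0$ if and only if $f$ admits a tower of order $n+1$.
\end{thm}

For torsion-free $\pi$ the two theorems form an induction: $(V_{n+1})$ holds exactly when $(V_n)$ holds and $\tau_n$ vanishes on all collections of spheres.

The relation HF comes from the following geometric fact, which also holds for any fundamental group.

\begin{thm}\label{thm3}
Consider capped surfaces in $X$ whose bodies are framed and disjointly embedded, and whose caps are framed and have interiors disjoint from the bodies. The caps may intersect each other and themselves. Then the spheres or disks obtained by surgery along caps admit Whitney towers of every order.
\end{thm}

Let $\sW_n(m)$ be the group of $m$-component framed links that bound order $n$ towers in $B^4$, modulo order $n+1$ Whitney tower concordance. Conant, Schneiderman and Teichner \cite{CST1,CST2} computed it for $n\not\equiv1 \bmod 4$. In order $4k-3$ they reduced the computation to \emph{higher-order Arf invariants} $\Arf_k$, where $\Arf_1$ records the Arf invariants of the components. The invariant $\Arf_k$ takes values in a quotient of $\Z/2\otimes\mathsf L_k$, where $\mathsf L_k$ is the degree $k$ part of the free Lie ring on $m$ generators. They conjectured that this quotient is all of $\Z/2\otimes\mathsf L_k$ \cite[Conjecture 1.17]{CST1}.

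\begin{thm}\label{thm4}
A boundary link whose components have trivial Arf invariant bounds Whitney towers of every order in $B^4$. Consequently:
\begin{enumerate}
\item[\rm(i)] $\Arf_k$ is trivial for every $k\geq2$;
\item[\rm(ii)] $\tau_n$ induces an isomorphism $\sW_n(m)\cong\TT_n(1,m)$ for every $n$;
\item[\rm(iii)] a link bounds Whitney towers of every order if and only if its Milnor invariants and the Arf invariants of its components all vanish.
\end{enumerate}
\end{thm}

The test case for the conjecture was the Bing double of the figure-eight knot, which is not slice \cite{Cha}. By Theorem~\ref{thm4} it bounds towers of every order.

In order 1 the hypothesis $(V_1)$ can be traded for additional ``intersection'' relations INT in the target \cite{ST1}. One would like to do the same in all orders, see \cite[Conjecture 1]{ST2} and the introduction of \cite{ST3}. Our last result shows that this cannot be done without losing Theorem~\ref{thm2}.

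\begin{thm}\label{thm5}
Consider triples $f$ of 2-spheres in compact simply connected 4-manifolds, presented by framed links.
\begin{enumerate}
\item[\rm(i)] There is a triple which admits a tower of order 2 but none of order 3, and for which the only quotient of $\TT_2(1,3)$ in which $\tau_2(\W)$ is independent of $\W$ is zero.
\item[\rm(ii)] No algorithm decides whether a triple admits a tower of order 7.
\end{enumerate}
\end{thm}

\begin{remn}
We do not know whether the condition on torsion in Theorem~\ref{thm1} is necessary. For $n=1$ the theorem of \cite{ST1} covers all groups, at the price of relations coming from projective planes.
\end{remn}

For $n\geq2$, the earlier invariance results known to us are those for $B^4$ and $S^4$ in \cite{ST2,CST1,CST2}, and those for manifolds obtained from $B^4$ by attaching 2-handles along a link that bounds an order $n$ tower. In the latter case invariance was known rationally \cite{ST2} and for trees without repeated labels \cite{ST3}. Our proof of Theorem~\ref{thm1} develops the comparison with $S^4$ used in \cite{ST3}. That paper also found that the order 2 indeterminacy is quadratic, which is the starting point for Theorem~\ref{thm5}.

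For knots, Theorem~\ref{thm4} is due to Schneiderman \cite{S1}. The proof of Theorem~\ref{thm3} combines three known techniques: the splitting of caps of Krushkal \cite{K} and Krushkal--Quinn \cite{KQ}, the conversion of caps into Whitney disks \cite{FQ,S2}, and the marker construction from symbolic dynamics \cite{Kr}, which we adapt to an action of the infinite dihedral group.

All manifolds are smooth and oriented, and $X$ need not be compact. The theorems are proved in the order \ref{thm3}, \ref{thm4}, \ref{thm2}, \ref{thm1}, \ref{thm5}.

\section{Preliminaries}\label{sec:prelim}

Our references for surfaces in 4-manifolds and Whitney towers are \cite{FQ,ST2,CST1}. An immersed surface is \emph{framed} if its normal bundle is trivial, relative to a given framing on the boundary. Adding a local kink changes the normal Euler number by $\pm2$. Homotopies of disks fix the framed boundary.

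A \emph{Whitney tower} is built from generically immersed framed spheres or properly immersed framed disks $A_1,\dots,A_m$ by adding finitely many framed immersed Whitney disks. Each of these pairs two intersections between surfaces already present, and their boundaries are disjointly embedded. The surface $A_i$ is assigned the rooted tree with one leaf, labelled $i$. A Whitney disk pairing intersections between surfaces with rooted trees $I$ and $J$ is assigned the tree $(I,J)$, formed by joining the two roots and adding a new root edge. An unpaired intersection $p$ between such surfaces is assigned the unrooted tree $t_p=\la I,J\ra$, formed by gluing the root edges into one edge. Orientations of the surfaces give a sign $\e_p$ and cyclic orders at the trivalent vertices.

The \emph{order} of a tree, and of the corresponding disk or point, is its number of trivalent vertices. A tower has \emph{order $n$} if all its unpaired intersections have order at least $n$. We say that the $A_i$ \emph{support} the tower, and that maps homotopic to them \emph{admit} it.

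The following observation is from \cite[Section 1]{ST3}.

\begin{lem}\label{lem:finger}
Let $f$ and $f'$ be homotopic collections of framed generically immersed spheres, and let $f'$ support an order $n$ tower $\W'$. After finger moves on $f$, it supports an order $n$ tower with the same signed trees as $\W'$. Any tower on $f$ survives these finger moves with the same signed trees.
\end{lem}

\begin{proof}
The normal Euler numbers agree, so $f$ and $f'$ are regularly homotopic. Hence they become ambiently isotopic after finger moves on both. The arc guiding a finger move can be taken to miss any given surfaces. The two new intersections are paired by a small embedded Whitney disk whose interior meets nothing.
\end{proof}

Let $t$ be a tree labelled by $\{1,\dots,r\}$, and let $\alpha=(\alpha_1,\dots,\alpha_r)$ consist of formal signed sums of rooted trees. We write $t(\alpha)$ for the result of grafting $\alpha_j$ onto every leaf labelled $j$ and expanding multilinearly. There are two operations which insert a tower $\V$ on surfaces $V_1,\dots,V_r$ into a tower $\W$ and realize this substitution.

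\emph{Tubing.} The towers are disjoint and the $V_j$ are spheres. We tube surfaces of $\W$ into parallel copies of the $V_j$.

\emph{Replacing cores.} The tower $\W$ lies in $Y\cup h_1\cup\dots\cup h_r$, where the $h_j$ are 2-handles attached to a 4-manifold $Y$. The tower $\V$ lies in a manifold $Y'$ glued to $Y$, and $V_j$ is a disk bounded by the framed attaching circle of $h_j$, oriented like the core. By transversality to the cocores, $\W$ meets $h_j$ after an isotopy only in parallel copies of the core, which contain no Whitney arcs or intersection points. We replace them by parallel copies of $V_j$.

In both cases let $\alpha_j$ be the sum, over the copies of $V_j$ used, of the rooted tree of the surface of $\W$ that receives the copy. Each term carries the sign that compares the two orientations.

\begin{lem}\label{lem:subst}
The result of either operation extends to a Whitney tower. Its unpaired intersections are those of $\W$, together with one for each term of $\e_p\,t_p(\alpha)$, where $p$ runs over the unpaired intersections of $\V$. Each new intersection has that term as its signed tree, up to {\rm AS}.
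\end{lem}

\begin{proof}
This is the usual construction of parallel towers, compare \cite{ST3}. The surfaces of $\W$ stay framed because the $V_j$ are framed.

Let $V$ be a Whitney disk of $\V$ pairing intersections between sheets $P$ and $Q$. Since $V$ is framed, its normal bundle has coordinates $(a,b)$ in which $P$ is the $a$-axis over one boundary arc and $Q$ is the $b$-axis over the other. We may position the parallel copies of $P$ at levels $b=b_i$ and those of $Q$ at levels $a=a_j$. The two intersections between the $i$th copy of $P$ and the $j$th copy of $Q$ are then paired by the framed disk $V\times(a_j,b_i)$. Do this for all Whitney disks of $\V$, in increasing order.

Parallel copies of framed surfaces meet only near intersections of the originals. So the new unpaired points lie near the unpaired points $p$ of $\V$, and there is one for each choice of a copy at every leaf of $t_p$. Reversing the orientation of the sheet at one leaf changes the sign of the signed tree modulo AS. This gives the signs.
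\end{proof}

\section{The invariant $\tau_n$}\label{sec:tau}

For a set $S$, let $\T_n(S)$ be the abelian group generated by order $n$ trees labelled by $S$, modulo AS and IHX. Let $\TT_n(S)$ be its quotient by FR and HF. We abbreviate $S=\{1,\dots,m\}$ to $m$. Note that each term of FR and HF is killed by 2, because of AS.

Fix a lift of each $A_i$ to the universal cover $\widetilde X$, or equivalently a whisker. Then $S=\pi\times\{1,\dots,m\}$ indexes all the lifts. Define $\T_n(\pi,m)$ and $\TT_n(\pi,m)$ as the $\pi$-coinvariants of $\T_n(S)$ and $\TT_n(S)$. The first is the group of the same name in \cite{ST2}, with the edge decorations moved to the leaves. Lifting an intersection $p$ to $\widetilde X$ labels $t_p$ by $S$, uniquely up to translation.

\begin{defi}
For a tower $\W$ of order $n$, set $\tau_n(\W)=\sum_p\e_p\,t_p$, summed over the unpaired intersections of order $n$. We regard it in $\T_n(\pi,m)$ or in $\TT_n(\pi,m)$, as indicated.
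\end{defi}

We will use the \emph{order-raising theorem} \cite[Theorem 2]{ST2}: if $\tau_n(\W)=0$ in $\T_n(\pi,m)$, then the $A_i$ are regularly homotopic, rel boundary, to surfaces that support a tower of order $n+1$.

For a finite set $F\subset S$, let $\W_F$ be the tower in $\widetilde X$ formed by those lifts of surfaces of $\W$ whose labels all lie in $F$. It is a finite tower of order $n$.

\begin{lem}\label{lem:cover}
Suppose that $\tau_n(\W_F)=\tau_n(\W'_F)$ in $\TT_n(F)$ for every finite $F\subset S$. Then $\tau_n(\W)-\tau_n(\W')\in\TT_n(\pi,m)$ is killed by a power of $2n+4$. It is zero if $\pi$ has no element of prime order dividing $2n+4$.
\end{lem}

\begin{proof}
All terms of any one relation use the same set of labels. So $\TT_n(S)=\bigoplus_F M_F$, where $M_F$ is generated by the trees whose set of labels is exactly $F$. The stabilizer $G$ of $F$ in $\pi$ acts freely on $F$ and is therefore finite. The group $\TT_n(\pi,m)$ is the sum of the coinvariants $(M_F)_G$, one for each orbit of sets $F$.

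An intersection that contributes to $(M_F)_G$ has exactly one free $G$-orbit of lifts with label set $F$. Hence the norm map $\nu\colon (M_F)_G\to M_F$ sends the $F$-component of $\tau_n(\W)$ to that of $\tau_n(\W_F)$. It remains to bound $\ker\nu$, which is certainly killed by $|G|$.

After inverting 2 the relations FR and HF disappear, and $M_F$ is graded by the multiplicities of the labels. The group $G$ permutes the summands. The stabilizer of a summand acts freely on $F$ and preserves multiplicities whose sum is $n+2$, so its order divides $n+2$. The norm map of that stabilizer is injective once $n+2$ is inverted, and hence so is $\nu$. Thus each element of $\ker\nu$ is also killed by a power of $2n+4$. Under the last hypothesis $|G|$ is prime to $2n+4$ by Cauchy's theorem, so $\ker\nu=0$.
\end{proof}

\section{Examples}\label{sec:examples}

Let $M$ be an aspherical 3-manifold, for instance a handlebody, and let $\pi=\pi_1M$. We show that every $z\in\TT_n(\pi,m)$ is $\tau_n(f)$ for spheres in a manifold with property $(V_n)$.

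Represent $z$ by an element of $\T_n(F)$ with $F$ finite. By \cite[Section 3]{CST1} this element is the invariant of an order $n$ tower on disks in $B^4$ indexed by $F$. Take the boundary connected sum of this ball with $M\times I$, and add $m$ trivial disks. Join the disk $(g,i)$ to the $i$th trivial disk by a boundary band representing $g$. Now attach 2-handles along the framed boundaries of the resulting $m$ disks. This closes them up to spheres $f_i$ in a manifold $X\simeq M\vee\bigvee^m S^2$, and the $f_i$ support a tower with invariant $z$. Every collection of classes in $\pi_2X$ is obtained by tubing trivial spheres into parallel copies of the $f_i$. So $X$ has property $(V_n)$ by Lemma~\ref{lem:subst}.

The first nontrivial instance of HF has order 5. With $J=(1,2)$ it sets
\[
\la 1,((2,J),(2,J))\ra+\la 2,((1,J),(1,J))\ra
\]
equal to zero. We will see in Section~\ref{sec:links} that this element is nonzero modulo AS, IHX and FR, and that it is the invariant of a tower on two spheres in $S^4$. So Theorem~\ref{thm1} would be false without HF.

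\section{Proof of Theorem~\ref{thm3}}\label{sec:capped}

We first fix the terminology, following \cite[Chapter 2]{FQ}. The \emph{body} $\Sigma$ is a compact, framed, properly embedded surface, possibly disconnected. It contains disjoint punctured tori, and replacing these by disks turns every component into a sphere or a disk. Each torus carries two simple curves that cross once. They bound a \emph{dual pair} of immersed \emph{caps} $c$ and $c^*$, with interiors disjoint from $\Sigma$. A cap is \emph{framed} if the normal direction of its boundary in $\Sigma$ extends to a nonvanishing normal field on the cap.

Each torus with its caps is then the image of a standard model: a punctured torus in $\R^3$ with one cap inside and one outside, thickened to a 4-ball in $\R^3\times\R$. These balls are immersed in $X$, and they overlap only in plumbings between caps. In the model a cap $c$ has a thickening $c\times I\subset\R^3$ which meets the torus in $\partial c\times I$. A sheet that crosses $c$ at $x$ appears as the arc $x\times I$, prolonged slightly, times the fourth coordinate.

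\emph{Surgery} along $c$ replaces $\partial c\times I$ by $c\times\partial I$. Surgery along one cap of each pair gives spheres and disks, and the fourth coordinate shows that they are framed. Their homotopy classes do not depend on the choice of caps, because the models are contractible.

\emph{Splitting} a cap $c$ is the following operation inside the model \cite{K,KQ}. Choose an arc in $c$ from $\partial c\cap\partial c^*$ to another boundary point, missing the intersection points, and add to $\Sigma$ a thin tube around it in $\R^3$. The two halves of $c$ become caps. Their duals are two parallel copies of $c^*$, one on each side of the foot of the tube. The hypotheses of the theorem are preserved, and so are the homotopy classes obtained by surgery.

A \emph{marked point} is a point $x$ in the domain of a cap which maps to an intersection. Let $[x]$ be its cap, and let $\bar x\neq x$ be the other marked point with the same image. By adding two local kinks of opposite signs we arrange that every cap has a marked point. We only split so that both halves have marked points. A \emph{walk} is a finite or infinite sequence $(x_i)$ of marked points with
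\[
[x_{i+1}]=[\bar x_i]^* .
\]
So a walk alternately crosses an intersection and passes to the dual cap. Every finite walk extends indefinitely in both directions. Fix $n\geq1$.

\begin{lem}\label{lem:signs}
After finitely many splittings the caps can be given signs, opposite on dual caps, with the following property. If $x_0,\dots,x_{n+1}$ is a walk with $[x_0]$ negative and $[x_1]$ positive, then $[x_1],\dots,[x_{n+1}]$ are all positive.
\end{lem}

We postpone the proof of the lemma and deduce the theorem. Let $A$ be the result of surgery along the negative caps. Its intersections and self-intersections come in fours, one set of four for each intersection between negative caps.

Suppose a sheet $P$ crosses a negative cap $c$ at a point $x$. Then $P$ meets $A$ in the two points $x\times\partial I$, with opposite signs. Choose an arc $\delta\subset c$ from $x$ to a point of $\partial c$ near $\partial c^*$. The band $\delta\times I$, together with the parallel copy of $c^*$ through the end of $\delta$, is a Whitney disk for these two points. It lies in $\R^3$. Its normal direction in $\R^3$ is tangent to $A$ along one boundary arc and normal to $P$ along the other, so it is framed. Its interior intersections are those of the copy of $c^*$. We call it a Whitney disk \emph{made from} $c^*$.

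We build $n$ layers of such disks. At each intersection between negative caps, choose one of the two marked points and call it $x_0$. The two copies of $[x_0]$ in $A$ are sheets crossing $[\bar x_0]$. So the four intersections are paired by two Whitney disks made from the positive cap $[\bar x_0]^*$. These disks form layer 1. For $j<n$, wherever a disk of layer $j$ crosses a negative cap $c$, we pair its two intersections with $A$ by a disk made from $c^*$. These disks form layer $j+1$.

This recipe determines how many parallel copies of each positive cap are needed. Choose all the copies first, and then choose the arcs $\delta$. In each negative cap we take the arcs disjoint from each other and from the remaining crossing points. We also make them avoid the short Whitney arcs that occur where this cap plays the role of $P$. The Whitney disk boundaries are then disjointly embedded, and the bands create no intersections.

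By induction, a disk of layer $j\leq n$ has order $j$ and is made from a cap $[\bar x_{j-1}]^*$, where $x_0,\dots,x_{j-1}$ is a walk with $[x_0]$ and $[\bar x_0]$ both negative. Any marked point $x_j$ on that cap continues the walk. By Lemma~\ref{lem:signs} the next cap $[\bar x_j]^*$ is positive, so $[\bar x_j]$ is negative. Thus every cap from which we made a Whitney disk crosses only negative caps. The interiors of the Whitney disks are therefore disjointly embedded and meet only $A$. The only unpaired intersections are between $A$ and layer $n$, so we have a tower of order $n$. \qed

\begin{proof}[Proof of Lemma~\ref{lem:signs}]
We first find a rule which assigns signs along walks and looks only a bounded distance in each direction. Then we split until the rule depends only on the cap.

\emph{Step 1: no walk is its own reverse.} Let $\Omega$ be the space of bi-infinite walks in the original capped surface, with the product topology. It is compact and has a basis of clopen sets. Define the shift and the reversal by
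\[
(\sigma x)_i=x_{i+1},\qquad (\rho x)_i=\bar x_{-1-i}.
\]
These are homeomorphisms of $\Omega$ with $\rho^2=1$ and $\rho\sigma=\sigma^{-1}\rho$, and $[(\rho x)_0]=[x_0]^*$.

No involution $\sigma^k\rho$ has a fixed point. Indeed, a fixed point satisfies $x_i=\bar x_{-1-k-i}$ for all $i$. For odd $k$ this gives $x_i=\bar x_i$ at $i=-(k+1)/2$. For even $k$ it gives $x_i=\bar x_{i-1}$ at $i=-k/2$, and hence $[x_i]=[x_i]^*$. Both are impossible.

\emph{Step 2: markers.} By Step 1 and compactness, $\Omega$ is covered by clopen sets $U_1,\dots,U_s$ with $U_j\cap\sigma^k\rho U_j=\emptyset$ for $|k|\leq2n$. Put $Z_0=\emptyset$ and
\[
Z_j=Z_{j-1}\cup\Big(U_j\smallsetminus\bigcup_{|k|\leq2n}\sigma^k(Z_{j-1}\cup\rho Z_{j-1})\Big).
\]
The set $Z=Z_s$ is clopen. Since each $\sigma^k\rho$ is an involution, induction on $j$ gives $Z\cap\sigma^k\rho Z=\emptyset$ for $|k|\leq2n$. By construction the sets $\sigma^k(Z\cup\rho Z)$ with $|k|\leq2n$ cover $\Omega$.

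Given $x\in\Omega$, call an integer $i$ a \emph{positive marker} if $\sigma^ix\in Z$, and a \emph{negative marker} if $\sigma^ix\in\rho Z$. We have just shown that markers of opposite signs are more than $2n$ apart, and that every integer is within $2n$ of a marker.

Fix any signs $\e_0$ on the original caps that are opposite on dual caps. Let $\e(x)$ be the sign of the marker nearest to $0$. If there are two nearest markers and their signs differ, put $\e(x)=\e_0([x_0])$. Replacing $x$ by $\rho x$ reflects the markers in $0$ and changes their signs. Hence
\[
\e(\rho x)=-\e(x).
\]
The function $\e$ is locally constant. By compactness there is an $M$ such that it depends only on $x_{-M},\dots,x_{M-1}$.

Consider the sequence of signs $\e(\sigma^ix)$, $i\in\Z$. Each integer has the sign of one of its nearest markers, and so do all integers between the two. So every maximal run of constant sign contains a marker. All integers within $n$ of a marker have its sign. Therefore every maximal run has length at least $2n+1$.

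\emph{Step 3: splitting.} This step is splitting to distance $M$, as in \cite{KQ}. After any sequence of splittings, each cap and each marked point lies over one at every earlier stage. This projection commutes with $c\mapsto c^*$ and $x\mapsto\bar x$, so it takes walks to walks. Call a cap $c$ \emph{$d$-determined} if all walks $x_0,\dots,x_{d-1}$ with $[x_0]=c$ project to the same walk in the original capped surface. Caps lying over a $d$-determined cap are $d$-determined, and every cap is $0$-determined.

Suppose that all caps are $d$-determined. Then the projection of a walk $x_0,\dots,x_d$ depends only on $x_0$. Take a dual pair $c,c^*$, and split $c$ into finitely many pieces on each of which this projection is constant. The pieces are $(d+1)$-determined. Now do the same to each of the resulting copies of $c^*$. This only replaces the pieces of $c$ by parallel copies, so all caps over $c$ and $c^*$ are now $(d+1)$-determined. No other dual pair has been multiplied. Treating the pairs in turn makes all caps $(d+1)$-determined. We may therefore assume that all caps are $M$-determined.

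For a cap $c$, choose a bi-infinite walk whose $0$th term lies on $c$, and let $x\in\Omega$ be its projection. The terms $x_0,\dots,x_{M-1}$ are determined by $c$. Applying $\rho$ shows that $x_{-M},\dots,x_{-1}$ are determined by $c^*$. So $\e(x)$ depends only on $c$, and we take it as the sign of $c$. Dual caps get opposite signs. Along any walk the runs of constant sign have length at least $2n+1$, which proves the lemma.
\end{proof}

\begin{remn}
The framing of the caps is essential. Two parallel copies of a twisted cap intersect each other. This new intersection lies over no old one, and it allows a walk to turn around and retrace its steps. This is how the classical Arf invariant escapes the argument.
\end{remn}

\section{Proof of Theorem~\ref{thm4}}\label{sec:links}

Let $L$ be a boundary link whose components have trivial Arf invariant, and choose disjoint connected Seifert surfaces. On each of them the quadratic form $q(a)=\operatorname{lk}(a,a^+)\bmod2$ has Arf invariant zero, so it vanishes on all members of some symplectic basis mod 2. The mapping class group surjects onto the symplectic group mod 2. Hence such a basis is represented by a standard system of simple curves $a_i,b_i$.

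Place the Seifert surfaces in the boundary of a smaller concentric ball $B'\subset B^4$, and join them to $L$ by radial annuli. This is the body $\Sigma$. Inside $\partial B'$, push the $a_i$ to the positive side of $\Sigma$ and the $b_i$ to the negative side. The resulting link bounds generically immersed disks in $B'$. Together with the annuli traced by the pushes, they form caps with interiors disjoint from $\Sigma$. The framing obstruction of each cap is congruent mod 2 to the value of $q$ on its boundary, so it can be removed by local kinks. By Theorem~\ref{thm3}, $L$ bounds Whitney towers of every order.

For the consequences we recall the results of \cite{CST1,CST2}, omitting $m$ from the notation. They involve \emph{twisted} towers, in which Whitney disks of at least half the order need not be framed. We write $\tw$ for the twist symbol of those papers. The group $\T^\tw_{2j}$ has extra generators $J^\tw$, one for each rooted tree $J$ of order $j$. Modulo the untwisted trees, these generators are killed by 2 and satisfy AS and the Jacobi identity in $J$.

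\begin{enumerate}
\item[(a)] Every element of $\T_n$ is the invariant of a tower $\W$ on disks in $B^4$, and $R_n(\tau_n(\W))=[\partial\W]$ defines an epimorphism $R_n\colon\T_n\to\sW_n$. A link is zero in $\sW_n$ exactly when it bounds a tower of order $n+1$. The map $R_n$ factors through $\widetilde\T_n=\T_n/\mathrm{FR}$, and for even $n$ it is an isomorphism of free abelian groups. There are analogous epimorphisms $R_n^\tw\colon\T_n^\tw\to\sW_n^\tw$ for twisted towers \cite[Theorems 1.3--1.5, 1.8]{CST1}.

\item[(b)] The Milnor invariants of length at most $n+1$ vanish on links that bound twisted towers of order $n$. Those of length $n+2$ define a homomorphism $\mu_n$ on $\sW_n^\tw$. The composite $\eta_n=\mu_nR_n^\tw$ is injective unless $n=4k-2$. In that case its kernel is isomorphic to $\Z/2\otimes\mathsf L_k$ and is generated by the $(J,J)^\tw$, where $J$ has $k$ leaves \cite[Theorems 1.11, 1.13, Proposition 1.14]{CST1}. The target of $\Arf_k$ is, by definition, isomorphic to the image of this kernel under $R_n^\tw$. For $k=1$ the kernel injects, and it is detected by the Arf invariants of the components \cite{CST2}.

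\item[(c)] The class $R^\tw_{4k-2}((J,J)^\tw)$ is represented by a boundary link \cite[Lemma 13 of the arXiv version]{CST2}.

\item[(d)] The realization maps form a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\T_{2j}&\to&\T^\tw_{2j}&\stackrel{\partial}{\to}&\widetilde\T_{2j-1}&\to&\T^\tw_{2j-1}\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\sW_{2j}&\to&\sW^\tw_{2j}&\to&\sW_{2j-1}&\to&\sW^\tw_{2j-1},
\end{array}
\]
where $\partial((i,J)^\tw)=\la i,(J,J)\ra$ \cite[Sections 4 and 5]{CST1}.
\end{enumerate}

For $k\geq2$ the boundary link in (c) bounds a twisted tower of order $4k-2\geq6$, so its components have trivial Arf invariant by (b). It therefore bounds towers of every order, and $R^\tw_{4k-2}((J,J)^\tw)=0$. This proves (i). It also shows that $\mu_n$ is injective for $n\neq2$. Part (iii) follows from this and (b) by induction on the twisted order, since by (d) a link that bounds a twisted tower of order $2j$ bounds a framed one of order $2j-1$.

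For (ii) only odd orders $2j-1$ need attention. In (d) the right vertical map is injective and the left one is surjective. A diagram chase gives
\[
\ker(\widetilde\T_{2j-1}\to\sW_{2j-1})=\partial(\ker R^\tw_{2j}).
\]
By (b) and (i), $\ker R^\tw_{2j}$ is zero unless $2j=4k-2$ with $k\geq2$, and then it is generated by the $(J,J)^\tw$. To compute their images, we use the following identity for $t=\la I,J\ra$, which holds modulo 2, AS and Jacobi:
\[
(I,J)=\sum_{v\in I}(\ell(v),t_v).
\]
It is clear if $I$ is a single leaf. For $I=(I_1,I_2)$ it follows by induction from $(I,J)=(I_1,(I_2,J))+(I_2,(J,I_1))$ and $t=\la I_1,(I_2,J)\ra=\la I_2,(J,I_1)\ra$. Taking $I=J$ shows that $\partial((J,J)^\tw)$ is the left side of HF. This proves (ii). \qed

\medskip
The kernel of $\partial$ is the image of $\T_{2j}$, on which $\eta_{2j}$ is injective \cite[Theorem 1.4]{CST1}. So the HF relators span a copy of $\Z/2\otimes\mathsf L_k$ in $\widetilde\T_{4k-3}$. Together with the next statement, this justifies the example at the end of Section~\ref{sec:examples}.

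\begin{cor}\label{cor:S4}
An element of $\T_n(m)$ is the invariant of an order $n$ tower on $m$ spheres in $S^4$ if and only if it vanishes in $\TT_n(m)$.
\end{cor}

\begin{proof}
Given a tower in $S^4$, remove a ball which meets each sphere in a trivial disk and misses the Whitney disks and intersection points. What remains is a tower bounded by the unlink, so its invariant lies in $\ker R_n$. Conversely, realize $z\in\ker R_n$ by a tower in $B^4$. Its boundary also bounds a tower of order $n+1$, and gluing the two balls gives a tower on spheres with invariant $z$. By Theorem~\ref{thm4}(ii), $\ker R_n$ is the kernel of $\T_n(m)\to\TT_n(m)$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

Suppose that $\tau_n(\W)$ vanishes in $\TT_n(\pi,m)$. Then $-\tau_n(\W)\in\T_n(\pi,m)$ is the image of a combination $z\in\T_n(F)$ of FR and HF relators, for some finite $F\subset\pi\times\{1,\dots,m\}$. By Corollary~\ref{cor:S4}, $z$ is the invariant of a tower on spheres indexed by $F$. We place this tower in a small ball in $X\smallsetminus\W$ and fix a lift of the ball to $\widetilde X$.

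Tube the sphere $(g,i)$ to $A_i$ along an arc whose lift runs from the chosen ball to the lift of $A_i$ indexed by $(g,i)$. This changes neither the homotopy classes nor the framings of the $A_i$. By Lemma~\ref{lem:subst} the new tower has order $n$, and its invariant is zero in $\T_n(\pi,m)$. The order-raising theorem now gives a tower of order $n+1$.

For the second assertion, note that a tower of order $n+1$ is a tower of order $n$ with $\tau_n=0$. \qed

\medskip
Only the first assertion is used in the next section.

\section{Proof of Theorem~\ref{thm1}}

Property $(V_n)$ passes to $\widetilde X$: project a collection of spheres to $X$, and lift a homotopy and a tower. By Lemma~\ref{lem:cover} it therefore suffices to prove the theorem for simply connected $X$, which we now assume. Since $n\geq1$, the intersection form of $X$ vanishes, and so $X$ is spin.

By a \emph{2-handlebody} we mean a compact connected submanifold $N=H\cup h_1\cup\dots\cup h_r$ of the interior of $X$, where $H$ is a 4-ball with 1-handles and the $h_j$ are 2-handles. A 2-handlebody can be enlarged to contain any finite 2-complex: put the complex in general position, connect it by arcs and take a regular neighborhood.

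\begin{defi}
A \emph{transfer of order $k$} for $N$ consists of an orientation-preserving embedding $H\subset S^4$ and an order $k$ tower $\V$ in $S^4\smallsetminus\inte H$, on disks bounded by the framed attaching circles of the $h_j$.
\end{defi}

Suppose that $N$ has such a transfer, and let $\W$ be an order $k$ tower on spheres $A_1,\dots,A_m$ in $N$. Replacing cores gives an order $k$ tower in $S^4$ by Lemma~\ref{lem:subst}. A term in which a Whitney disk of $\W$ receives a copy has order greater than $k$. So Corollary~\ref{cor:S4} gives
\begin{equation}\label{eq:transfer}
\tau_k(\W)+\tau_k(\V)(\alpha)=0\quad\mbox{in }\TT_k(m),\qquad \alpha_j=\sum_i a_{ij}\cdot i,
\end{equation}
where $a_{ij}$ is the intersection number of $A_i$ with the cocore of $h_j$. The second term depends only on the transfer and on the classes of the $A_i$ in $H_2N$.

\begin{lem}\label{lem:transfer}
Every 2-handlebody in $X$ has a transfer of order $n$.
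\end{lem}

The theorem follows. Given order $n$ towers on two homotopic collections of spheres, we may assume by Lemma~\ref{lem:finger} that both are supported by the same immersion. Choose a 2-handlebody that contains both towers, and a transfer of order $n$ for it. By \eqref{eq:transfer} the two invariants agree. \qed

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
We show by induction on $k\leq n$ that every 2-handlebody $N$ has a transfer of order $k$.

For $k=0$, embed $H$ in $S^4$, twisting the 1-handles so that the spin structures from $X$ and $S^4$ agree. The complement is simply connected, so the attaching circles bound generically immersed disks in it. The framing induced by such a disk and the framing of the 2-handle are both compatible with the spin structure on $H$. They therefore differ by an even number, which we remove by local kinks.

Now let $k<n$, and assume the statement in order $k$ for all 2-handlebodies. Let $C_1,\dots,C_r$ be the cores of the 2-handles of $N$. Since $X$ is simply connected and $H$ is a thickened graph, $H$ lies in the interior of a ball $B\subset X$. Close up each $C_l$ to a sphere $s_l$ by a null-homotopy of $\partial C_l$ in $B$. After a small perturbation and local kinks, the $s_l$ are framed generic immersions. By $(V_n)$ and Lemma~\ref{lem:finger}, finger moves turn them into spheres $s'_l$ which support a tower of order $k+1$.

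These homotopies take place in a regular neighborhood of the union of $B$, the cores and finitely many arcs. Enlarge this neighborhood to a 2-handlebody $N'=H'\cup\bigcup h'_j$ which contains the tower, keeping $B\subset H'$. By induction $N'$ has a transfer $\V'$ of order $k$.

The ball $B$ misses the cocores of the $h'_j$, so $C_l$, $s_l$ and $s'_l$ have the same intersection numbers with these cocores. Let $\alpha$ be the corresponding substitution. Applying \eqref{eq:transfer} to the order $k+1$ tower on the $s'_l$ gives $\tau_k(\V')(\alpha)=0$ in $\TT_k(r)$.

The disks $C_l$ form a tower without intersections in $N'\smallsetminus\inte H$. Replace cores in this tower, using $H\subset H'\subset S^4$. By Lemma~\ref{lem:subst} we obtain an order $k$ tower in $S^4\smallsetminus\inte H$, on disks bounded by the framed attaching circles of $N$. Its invariant is $\tau_k(\V')(\alpha)$, which is zero in $\TT_k(r)$. By Theorem~\ref{thm2} these disks admit a tower of order $k+1$. This is a transfer of order $k+1$ for $N$.
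\end{proof}

\section{Proof of Theorem~\ref{thm5}}

We compute all values of $\tau_n(\W)$ in a family of manifolds where $(V_n)$ fails. Let $k$ be even and $n=2k+2$. Then FR and HF are absent in orders $k$ and $n$.

Given $t\in\T_n(3)$ and $\omega\in\T_k(r)$, choose framed links $L_0$ and $L_1$ which bound towers $\W_0$ and $\W_1$ in $B^4$, of orders $n$ and $k$, with invariants $t$ and $-\omega$. The Bing doubling construction of \cite[Section 3]{CST1} produces such links algorithmically. Let $X$ be $B^4$ with 2-handles attached along the split union of $L_0$ and $L_1$. The cores close up the disks of $\W_0$ to three spheres $f$, and those of $\W_1$ to spheres $e_1,\dots,e_r$.

\begin{lem}\label{lem:values}
The invariants of the order $n$ towers admitted by $f$ are exactly the elements $t-\omega(\alpha)$, where $\alpha_1,\dots,\alpha_r$ are integer combinations of rooted trees $(i,i')$ with $i,i'\in\{1,2,3\}$. Hence $f$ admits a tower of order $n+1$ if and only if $t=\omega(\alpha)$ for some such $\alpha$.
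\end{lem}

\begin{proof}
Finger moves on $f$ create embedded Whitney disks with any prescribed trees $(i,i')$. Tubing them into parallel copies of the $e_j$ realizes $t-\omega(\alpha)$ by Lemma~\ref{lem:subst}.

Conversely, let $\W$ be an order $n$ tower admitted by $f$. By Lemma~\ref{lem:finger} we may assume that its spheres differ from $f$ by finger moves that miss all cocores. Replace the cores by the mirror images of $\W_0$ and $\W_1$ in the other hemisphere of $S^4$. These have invariants $-t$ and $\omega$, by Corollary~\ref{cor:S4} applied to their unions with $\W_0$ and $\W_1$.

The handles of $L_0$ contribute $-t$ and trees of higher order. Only Whitney disks cross the cocores of the handles of $L_1$. So these handles contribute trees with at least $2(k+2)=n+2$ leaves. Those with exactly $n+2$ leaves add up to $\omega(\alpha)$, where $\alpha$ records the crossings by Whitney disks of order 1. Corollary~\ref{cor:S4} gives $\tau_n(\W)-t+\omega(\alpha)=0$.

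The last assertion follows from the order-raising theorem.
\end{proof}

To prove (i), take $k=0$, $r=2$, $\omega=\la1,2\ra$ and
\[
t=\la(1,2),(1,2)\ra+\la(2,3),(2,3)\ra+\la(3,1),(3,1)\ra .
\]
The values of $\tau_2$ are the elements $t-\la\alpha_1,\alpha_2\ra$. Their differences include all generators of $\T_2(3)$, so they agree only in the zero quotient.

Send the labels to a basis of $\R^3$, and send $\la(a,b),(c,d)\ra$ to $(a\wedge b)(c\wedge d)$ in the symmetric square of $\Lambda^2\R^3$. This respects AS. It respects IHX because the image of the relator is alternating in four vectors of $\R^3$. The image of $t$ is a quadratic form of rank 3, whereas the image of $\la\alpha_1,\alpha_2\ra$ is a product of two linear forms. So $f$ admits no tower of order 3.

To prove (ii), take $k=2$ and $n=6$, and put
\[
u_1=(3,1),\qquad u_2=(3,2),\qquad t=\la(u_1,u_2),(u_1,u_2)\ra .
\]
Evaluating brackets as cross products and $\la\ ,\ \ra$ as the inner product, on the standard basis of $\R^3$, sends $t$ to 1. So $t$ has infinite order.

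Let $Q=\sum q_{abcd}\,p_{ab}p_{cd}$ be an integral quadratic form in variables $p_{ab}$ with $1\leq a,b\leq r$, and set $\omega=\sum q_{abcd}\la(a,b),(c,d)\ra$. The Jacobi identity and AS give $((I,I),J)=0$ for all rooted trees $I$ and $J$. So terms $(i,i)$ in $\alpha$ contribute nothing, and we may write
\[
\alpha_a=v_a u_1+w_a u_2+z_a(1,2),\qquad v_a,w_a,z_a\in\Z .
\]
The group $\T_6(3)$ is graded by the number of leaves labelled 3. By the same identity, the part of $\omega(\alpha)$ with four such leaves is $Q(p)\,t$, where $p_{ab}=v_aw_b-v_bw_a$. This part is all of $\omega(\alpha)$ if the $z_a$ vanish. By Lemma~\ref{lem:values}, $f$ admits a tower of order 7 if and only if $Q(p)=1$ for some $v,w\in\Z^r$.

It remains to encode a finite system of integer equations of degree at most 2 in unknowns $y_1,\dots,y_s$. Use the $r=2s+2$ indices $1$, $2$, $a'$ and $a''$, where $1\leq a\leq s$. Consider the linear forms
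\[
p_{1a'},\qquad p_{a''2},\qquad p_{a'2}-p_{1a''}\qquad(1\leq a\leq s).
\]
Add one further linear form for each equation, obtained by replacing the monomials $1$, $y_a$ and $y_ay_b$ by $p_{12}$, $p_{a'2}$ and $p_{a'b''}$. Let $Q$ be $p_{12}^2$ plus twice the sum of the squares of all these forms.

Then $Q(p)=1$ exactly when $p_{12}=\pm1$ and all the forms vanish. The group $GL_2(\Z)$ acts on pairs $(v,w)$ and changes $p$ at most by a sign. So if $p_{12}=\pm1$ we may assume that $(v_1,w_1)=(1,0)$ and $(v_2,w_2)=(0,1)$. The displayed forms then vanish exactly when $(v_{a'},w_{a'})=(y_a,0)$ and $(v_{a''},w_{a''})=(0,y_a)$ for some integers $y_a$. The remaining forms vanish exactly when these integers solve the system.

Every Diophantine equation can be converted into such a system by introducing new unknowns. An algorithm as in (ii) would therefore solve Hilbert's tenth problem, which is impossible \cite{Ma}. \qed

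\end{document}
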